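\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\T{{\mathbb T}}
\def\s{\sigma}
\def\one{{\mathbf 1}}
\def\feig{{\mathrm{feig}}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CR}{{\mathcal R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Freezing transitions of Feigenbaum maps]
{Renormalization, freezing transitions and rigidity of dimension for Feigenbaum Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

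\begin{abstract}
Let $g$ be a fixed point of quadratic-like renormalization, such as the Feigenbaum-Coullet-Tresser map. For a map $f$ in the universality class of $g$, the pressure $\CP(\gamma)$ of $-\gamma\log|f'|$ on the Julia set freezes onto the postcritical Cantor set when $\gamma$ reaches the hyperbolic dimension. We determine the order of this transition for every such $f$, in terms of its dimension. For $g$ itself, $\CP(\gamma)\asymp\exp(-\kappa/\sqrt{\delta_*-\gamma})$, where $\delta_*$ is the dimension of $g$. Maps of larger dimension obey power laws with a universal exponent function. We also prove that the dimension is constant near $g$ in its hybrid class, and that it becomes exactly $\delta_*$ after finitely many renormalizations. In particular, all sufficiently small Julia sets of the Feigenbaum polynomial have the same Hausdorff dimension, and they carry no invariant measure of positive exponent and full dimension.
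\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A dynamical system \emph{freezes} if its equilibrium state stops changing beyond some finite inverse temperature. Bruin and Leplaideur \cite{BL} investigated fixed points of renormalization as a source of such transitions. Their frozen phase is a quasi-crystal, that is, a non-periodic uniquely ergodic system of zero entropy. The symbolic side of this programme has since been developed, see \cite{BCHL} for the Thue-Morse subshift and \cite{CKQ} for subshifts over $\Z^d$. There the potential is built from the subshift one wants to reach.

One example in \cite{BL} comes with its own potential. It is the fixed point $f_\feig$ of period doubling, acting on its complex Julia set, with the potential $-\gamma\log|f_\feig'|$. Bruin and Leplaideur showed that its pressure reaches zero at some $\gamma\le2$, whereas their locally constant model of this potential has no transition. The nature of the transition of $f_\feig$ was not determined.

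For infinitely renormalizable quadratic polynomials with a priori bounds, Przytycki and Rivera-Letelier \cite{PRL} proved that the pressure is analytic between $0$ and its first zero, which is the hyperbolic dimension. This number was studied by Avila and Lyubich \cite{AL}. It equals the Hausdorff dimension when the Julia set has zero area, and it does not increase under renormalization. In a stationary hybrid class it is smallest at the fixed point, and its supremum is $2$. They also showed that the Poincar\'e series of a fixed point converges at the critical exponent. Dudko and Sutherland \cite{DS} proved that $\HD(J(f_\feig))<2$, while other stationary combinatorics give Julia sets of positive area \cite{AL2}.

To our knowledge two questions have remained open. How does the pressure of a Feigenbaum map reach zero? And does renormalization lower the dimension forever, or does it attain the value of the fixed point? We answer both.

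Essential singularities of the pressure were found earlier in other settings. Bruin and Todd \cite{BT} obtained bounds of the form $\exp(-C/\sqrt{x})$ for countably piecewise linear Fibonacci maps, where the depth of an orbit is an explicit random walk. Coronel and Rivera-Letelier \cite{CRL} constructed a quadratic map whose pressure behaves like $\exp(-x^{-2})$. We borrow the idea of a walk on the renormalization levels from \cite{AL,BT}; see also \cite{GJK} for walks with a boundary. The alternative between Theorems~\ref{th:flat} and \ref{th:power} below resembles the one between free and pinned walks near a wall \cite{Fi}.

\subsection{Statements of results}
All quadratic-like maps $f:U_f\to V_f$ have their critical point at $0$, and all renormalizations are simple in the sense of \cite{M1}. We fix a \emph{fixed point of renormalization} $g:U_g\to V_g$. Thus $g$ is renormalizable with some period $p\ge2$, its small Julia set is $\lambda J(g)$ with $0<|\lambda|<1$, and
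$$
g^p(\lambda z)=\lambda g(z)\qquad\text{near }J(g).
$$
The period need not be minimal, so periodic points of renormalization are included. The map $g$ need not be real.

The \emph{universality class} $\CF$ of $g$ consists of the quadratic-like maps $f$ such that $f$ itself ($q=1$), or a renormalization $f^q$, is hybrid equivalent to $g$. We write $\CR^nf$ for the renormalization of period $qp^n$. For $g=f_\feig$, the class contains the Feigenbaum polynomial $z^2-1.401155\ldots$ and its counterpart in every small copy of the Mandelbrot set.

The postcritical set $\K_f$ of $f\in\CF$ is an adding machine, whose invariant probability we denote by $\mu_\K$. Put $\chi(\mu)=\int\log|f'|\,d\mu$ and
$$
\CP(\gamma)=\sup\{h_\mu(f)-\gamma\chi(\mu):\ \mu\text{ an invariant probability on }J(f)\}.
$$
This function is convex. It is positive on an interval $[0,\delta(f))$ and zero on $[\delta(f),\infty)$, and $\delta(f)\in(0,2]$ is the hyperbolic dimension of $J(f)$; see the Appendix. We set $\delta_*=\delta(g)$. The \emph{Poincar\'e series} is
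$$
\Xi_f(\gamma)=\sum_{m\ge0}\ \sum_{f^m(w)=z}|(f^m)'(w)|^{-\gamma}.
$$
Its convergence does not depend on $z\in V_f\setminus\K_f$. The symbol $\asymp$ means that the ratio of the two sides lies between two positive constants.

\subsubsection{Results on the dimension}

\begin{theorem}[Rigidity]\label{th:rigid}
We have $\delta(f)=\delta_*$ and $\Xi_f(\delta_*)<\infty$ in each of the following cases.
\begin{enumerate}
\item $f=\CR^nF$, where $F\in\CF$ is arbitrary and $n$ is sufficiently large.
\item $f$ is conjugate to $g:U_g\to V_g$ by a hybrid conjugacy of dilatation less than a constant $K_0(g)>1$.
\end{enumerate}
\end{theorem}

Zero area is preserved by quasiconformal maps. So \cite[Theorem C]{AL} and \cite{DS}, recalled above, give the following.

\begin{corollary}
Let $F$ be the Feigenbaum polynomial, or any map in the class of $f_\feig$. Then $\HD(J(\CR^nF))=\HD(J(f_\feig))$ for all sufficiently large $n$.
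\end{corollary}

The dimension is not constant on the hybrid class of $f_\feig$ \cite{AL}. By Theorem~\ref{th:rigid}(2), it therefore fails to be real analytic on some holomorphic families of quasiconformally conjugate maps. For hyperbolic maps this cannot happen \cite{Ru}.

\subsubsection{Results on Thermodynamic Formalism}
Every $f\in\CF$ has $\delta(f)\ge\delta_*$, so the next two theorems cover the whole class.

\begin{theorem}[Essential singularity]\label{th:flat}
There is a constant $\kappa=\kappa(g)>0$ with the following property. If $f\in\CF$ and $\Xi_f(\delta_*)<\infty$, then
$$
\CP(\gamma)\asymp\exp\left(-\frac{\kappa}{\sqrt{\delta_*-\gamma}}\right)\qquad\text{as }\gamma\uparrow\delta_*.
$$
This applies to $g$ and to all maps in Theorem~\ref{th:rigid}. If $\delta(f)=\delta_*$ and $\Xi_f(\delta_*)=\infty$, then the same lower bound holds, and the upper bound holds with some positive constant in place of $\kappa$.
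\end{theorem}

\begin{theorem}[Power laws]\label{th:power}
There is a continuous increasing function $\theta$ on $[\delta_*,\infty)$, depending only on $g$, which is analytic on $(\delta_*,\infty)$, satisfies $\theta(\delta)\sim\frac{2\pi}{\kappa}\sqrt{\delta-\delta_*}$ as $\delta\downarrow\delta_*$, and has the following property. If $f\in\CF$ and $\delta=\delta(f)>\delta_*$, then as $\gamma\uparrow\delta$,
$$
\CP(\gamma)\asymp\begin{cases}
(\delta-\gamma)^{1/\theta(\delta)}&\text{if }\theta(\delta)<1,\\
(\delta-\gamma)/|\log(\delta-\gamma)|&\text{if }\theta(\delta)=1,\\
\delta-\gamma&\text{if }\theta(\delta)>1.
\end{cases}
$$
\end{theorem}

On the hybrid class of $f_\feig$ the dimension takes every value in $[\delta_*,2)$, see \cite{AL}. Hence every sufficiently large critical exponent occurs.

\begin{theorem}[The frozen phase]\label{th:eq}
Let $f\in\CF$. For $\gamma>\delta(f)$ the only equilibrium state is $\mu_\K$. For $\gamma=\delta(f)$ it is the only one if and only if $\theta(\delta(f))\le1$.
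\end{theorem}

An ergodic measure of positive exponent has dimension $h_\mu/\chi(\mu)$. So such a measure of dimension $\delta(f)$ exists exactly when $\theta(\delta(f))>1$. There is none for the maps in Theorem~\ref{th:rigid}.

We do not compute how many renormalizations are needed in Theorem~\ref{th:rigid}. In particular, we do not decide which of Theorems~\ref{th:flat} and \ref{th:power} applies to the unrenormalized Feigenbaum polynomial.

\subsection{Outline of the paper}
In Section~\ref{sec:renorm} we accelerate the dynamics by applying the $n$-th renormalization at distance about $|\lambda|^n$ from $0$. We choose $n$ at random, using a smooth partition of unity. This preserves the Poincar\'e series at a suitable point and makes a Markov partition unnecessary. For the fixed point we obtain an expanding system on the torus $\C^*/\lambda^\Z$, with a pressure $Q(\gamma,\s)$ in which $\s$ is dual to the depth.

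In Section~\ref{sec:thermo} we use the eigenfunctions of this system as sub- and supersolutions for $f$. For $\gamma>\delta_*$ the equation $Q(\gamma,\s)=0$ has two real roots, whose difference gives $\theta$. They merge at $\delta_*$, and then acquire imaginary parts $\pm\omega$ with $\omega\asymp\sqrt{\delta_*-\gamma}$. The corresponding real solutions change sign after $\pi/\omega$ levels. One step at that depth takes time $p^{\pi/\omega}$, and the pressure turns out to be the inverse of this time. The Appendix relates $\CP$ to the Poincar\'e series.

\section{Renormalization and accelerated dynamics}\label{sec:renorm}

\subsection{General results on the fixed point}
We use the following facts from McMullen's books.
\begin{enumerate}
\item[(F1)] For $f\in\CF$ the filled Julia set has empty interior, and $f$ is topologically exact on it. Small Julia sets of the same period meet only at periodic points. The set $\K_f$ is a Cantor set containing $0$, on which $f$ is conjugate to an adding machine \cite{M1}.
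\item[(F2)] The set $\bigcup_{n\ge0}\lambda^{-n}J(g)$ is dense in $\C$ \cite[Theorem 8.7]{M2}.
\item[(F3)] A hybrid conjugacy $H$ from $g$ to a quadratic-like map satisfies $H(z)=c_Hz+O(|z|^{1+\alpha_0})$ at $0$, for some $c_H\neq0$ and $\alpha_0>0$ \cite[Chapter 9]{M2}.
\end{enumerate}
We also use Koebe's theorem and the shrinking lemma. On a closed disc in $V_f\setminus\K_f$, the inverse branches of $f^m$ have uniformly bounded distortion, and the diameters of their images tend uniformly to $0$.

We write $\K=\K_g$. The letters $c,C$ denote positive constants that may change from line to line.

\begin{lemma}\label{lem:dom}
The map $g$ is even. It has a quadratic-like restriction $g:U\to V$ with $U=-U$, $\lambda V\subset g^{-1}(U)$ and $\K\cap\lambda V=\lambda\K$, for which there are univalent maps $\Psi_1,\dots,\Psi_p:V\to U$ satisfying
$$
g^i(\lambda z)=\Psi_i(g(z))\quad(z\in U),\qquad \Psi_p(z)=\lambda z.
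$$
\end{lemma}

\begin{proof}
Let $\iota$ be the deck involution of $g$. By the fixed point equation, $\lambda^{-1}\iota(\lambda z)$ is also a deck involution near $0$. So $\iota$ commutes with $z\mapsto\lambda z$, and hence $\iota(z)=-z$.

The domains $W_m=g^{-m}(V_g)$ shrink to $J(g)$. Suppose the fixed point equation holds on $W_{m_0}$. Iterating it gives $\lambda W_m\subset W_{p(m-m_0+1)}$ for $m\ge m_0$. Take $V=W_m$ and $U=W_{m+1}$ with $m$ large. Then $g^i(\lambda V)\subset g^{-1}(U)$ for $0\le i\le p$. The even map $z\mapsto g^i(\lambda z)$ factors through $g$, which defines $\Psi_i$. It is univalent because $g^{p-i}(\Psi_i(z))=\lambda z$. Finally, the compact set $\K\setminus\lambda\K$ misses $\lambda J(g)$ by (F1), so it misses $\lambda V$ for large $m$.
\end{proof}

The maps $\Psi_i$ contract the hyperbolic metric of $V$ by a uniform factor. By induction, for $z\in U$ and $i_1,\dots,i_n\in\{1,\dots,p\}$,
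\begin{equation}\label{eq:ifs}
g^j(\lambda^nz)=\Psi_{i_1}\circ\dots\circ\Psi_{i_n}(g(z)),\qquad j=1+\sum_{k=1}^n(i_k-1)p^{k-1}.
\end{equation}
So the sets $g^j(\lambda^nU)$, $0\le j\le p^n$, which all meet $\K$, have exponentially small diameters.

Put $X_i=\Psi_i(\K)$ and $X=X_1\sqcup\dots\sqcup X_{p-1}=\K\setminus\lambda\K$. The zeros of $g$ are $\pm x_*$, where $x_*=\Psi_{p-1}(0)\in X$ and $-x_*\notin\K$.

Fix a smooth function $\psi:\C\to[0,1]$ with compact support in $U$, equal to $1$ near the closure of $g^{-1}(U)$. For $n\in\Z$ put
$$
\psi_n(z)=\psi(\lambda^{-n}z),\qquad\varphi_n=\psi_n-\psi_{n+1},\qquad g_n(z)=\lambda^ng(\lambda^{-n}z)\quad(z\in\lambda^nU).
$$
The $\varphi_n$ form a partition of unity on $\C^*$. The support of $\varphi_0$ is compact in $U\setminus\{0\}$, and $\varphi_0=1$ near $X$. The \emph{level} of a point is
$$
\ell(z)=\log|z|/\log|\lambda|,\qquad\text{so that }\ \ell(\lambda z)=\ell(z)+1.
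$$

\subsection{Steps, paths and the Poincar\'e series}\label{ss:steps}
Let $f\in\CF$, $J=J(f)$ and $J^*=J\setminus\{0\}$. Note that $\ell$ is bounded below on $J^*$. Let $H$ be a hybrid conjugacy, $H\circ g=f^q\circ H$ near $J(g)$, and rescale $f$ so that $c_H=1$. Put
$$
H_n(z)=\lambda^{-n}H(\lambda^nz),\qquad\tau_n=qp^n,\qquad f_n=f^{\tau_n}|_{H(\lambda^nU)}.
$$
By (F3) and \eqref{eq:ifs}, there are $n_0$, $\zeta$ and $\rho<1$ such that, for $n\ge n_0$, the conjugacy equation holds on $g^j(\lambda^nU)$ for $0\le j<p^n$, and
\begin{equation}\label{eq:close}
\sup_{z\in V}|H_n(z)-z|\le\zeta\rho^n.
\end{equation}
We increase $n_0$ so that $\K_f\cap H(\lambda^nV)=H(\lambda^n\K)$ for $n\ge n_0$, which is automatic if $q=1$. We also make $\zeta\rho^{n_0}$ smaller than a threshold depending only on $g$ and $\psi$. Then, for $n\ge n_0$, we have $\supp\psi_n\subset H(\lambda^nU)$ and $\psi_n=1$ near $H(\lambda^nJ(g))$. Moreover
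\begin{equation}\label{eq:conv}
\lambda^{-n}f_n(\lambda^nz)=H_n\circ g\circ H_n^{-1}(z)=g(z)+O(\zeta\rho^n)
\end{equation}
on a fixed neighbourhood of $\supp\psi$.

A \emph{step of index} $n\ge n_0$ is a transition $w\to f_n(w)$ with $w\in\supp\varphi_n$. It has \emph{weight} $\pi=\varphi_n(w)$ and \emph{duration} $\tau=\tau_n$. The \emph{outer step} is $w\to f(w)$, for $w\in J\cap\supp(1-\psi_{n_0})$. It has index $n_0-1$, weight $1-\psi_{n_0}(w)$ and duration $1$. The weights of the steps leaving a point of $J^*$ add up to $1$. A \emph{path} is a succession of steps.

At most two steps of a given index end at a given point. There is a constant $C_0$ such that every step $w\to z$ of index $n$ satisfies
\begin{equation}\label{eq:step}
|\ell(w)-n|\le C_0,\qquad\ell(w)\le\ell(z)+C_0,\qquad|(f^\tau)'(w)|\asymp1.
\end{equation}
Looking for $w$ near $\lambda^nx_*$, we can also arrange that
\begin{equation}\label{eq:full}
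\text{if }C_0\le n\le\ell(z)-C_0,\text{ then a step of index $n$ and weight $1$ ends at }z.
\end{equation}

Let $z_0$ be the preimage of $0$ under $f$ that does not belong to $\K_f$.

\begin{lemma}\label{lem:skip}
\begin{enumerate}
\item There is a disc $\Delta$ centred at $z_0$, with $\overline\Delta\subset U_f\setminus\K_f$, over which no step jumps: $f^j(w)\notin\Delta$ whenever a step of duration $\tau$ starts at $w$ and $0<j<\tau$.
\item There is no infinite backward path $\dots\to w_{-1}\to w_0$ in $\K_f\setminus\{0\}$.
\item For each compact $Y\subset J\setminus\K_f$ there are $c,C$ such that $f^m(w)\in Y$ implies
$\log|(f^m)'(w)|\ge c\,\#\{0\le j\le m:f^j(w)\in Y\}-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:ifs}, the compact sets $f^j(\supp\varphi_n)$, $0<j<\tau_n$, approach $\K_f$ uniformly as $n\to\infty$. It is thus enough to show that none of them contains $z_0$. Suppose $z_0=f^j(w)$ with $w\in\supp\varphi_n$. Since $f^{j+1}(w)=0$ and $f_n'(w)\ne0$, we have $j+1=\tau_n$. Hence $w=H(\pm\lambda^nx_*)$. These two points have the same image under $f$, because $f_n$ has degree two and its deck involution is that of $f$. One of them lies in $\K_f$. So $z_0\in\K_f$, which is false.

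(2) Only one step starts at a given $w\in\K_f\setminus\{0\}$. Its index is the largest $n\ge n_0$ with $w\in H(\lambda^n\K)$, or $n_0-1$ if there is no such $n$. Along a path in $\K_f$ this index never decreases, and it increases at least once in every $\tau_{n_0}+p$ steps. Since it is bounded below, backward paths are finite.

(3) Let $\Omega_f=V_f\setminus\K_f$. The map $f:f^{-1}(\Omega_f)\to\Omega_f$ is a covering, and $f^{-1}(\Omega_f)\subsetneq\Omega_f$. So $f$ expands the hyperbolic metric of $\Omega_f$, by a uniform factor on $Y\cap f^{-1}(\Omega_f)$. The density of this metric is bounded below on $J\setminus\K_f$ and bounded above on $Y$.
\end{proof}

For an arbitrary function $u$ on $J^*$ define
$$
\CL_{\gamma,s}u(z)=\sum_{w\to z}\pi\,e^{-s\tau}\,|(f^\tau)'(w)|^{-\gamma}\,u(w).
$$
The sum is finite by \eqref{eq:step}. For $u\ge0$ and $z\in J\setminus\K_f$ we have
\begin{equation}\label{eq:poinc}
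\sum_{k\ge0}\CL^k_{\gamma,s}u(z)\le\sum_{m\ge0}\ \sum_{f^m(w)=z}e^{-sm}|(f^m)'(w)|^{-\gamma}u(w),
\end{equation}
\emph{with equality if} $z\in\Delta$. Indeed, start at $w$ and choose successive steps at random according to their weights. On the left, the term $(m,w)$ is multiplied by the probability that the elapsed time takes the value $m$. By Lemma~\ref{lem:skip}(1), this probability is $1$ if $z\in\Delta$.

Let $Z(\gamma,s)\ge1$ be the right side of \eqref{eq:poinc} for $u=1$ and $z=z_0$. Thus $Z(\gamma,0)=\Xi_f(\gamma)$. A telescoping sum shows that
\begin{equation}\label{eq:super}
\text{if }u\ge0\text{ and }\CL_{\gamma,s}u\le u-c\text{ on }J^*,\text{ then }Z(\gamma,s)<\infty.
\end{equation}

\subsection{The transfer operator of the tower}
The maps $g_n$, $n\in\Z$, form McMullen's tower \cite{M2}. Its steps are $w\to g_n(w)$, for $w\in\supp\varphi_n$, with weight $\varphi_n(w)$. They satisfy \eqref{eq:step}, and also \eqref{eq:full} without the lower bound on $n$. Let $w_0\to\dots\to w_k\neq0$ be a path of the tower, and let $F$ be the composition of its maps. The \emph{expansion} of the path is $|F'(w_0)|\,|w_0|/|w_k|$.

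\begin{lemma}\label{lem:exp}
There is $\Lambda>1$ such that every path of $k$ steps has expansion at least $c\Lambda^k$.
\end{lemma}

\begin{proof}
Expansion is multiplicative, and for one step it is bounded below. Let $\widehat\K=\{0\}\cup\bigsqcup_{n\in\Z}\lambda^nX$. By Lemma~\ref{lem:dom}, $\widehat\K\cap\lambda^nV=\lambda^n\K$.

\emph{Step 1: paths near $\widehat\K$.} Let $O_i\Subset\Psi_i(V)\setminus\{0\}$ be small neighbourhoods of the $X_i$, $1\le i<p$, on which $\varphi_0=1$. Put $O'=\bigcup_iO_i$ and $O=\bigcup_n\lambda^nO'$. If they are small enough, then $g(O_i)\cap O\subset O_{i+1}$ for $i<p-1$, and $g(O_{p-1})\cap O\subset\bigcup_{d\ge1}\lambda^dO'$.

Consider a path that stays in $O$ and starts at $\lambda^nx$, with $x\in O_i$. After $p-i$ steps it reaches a point $\lambda^{n+d}x'$, with $d\ge1$ and $x'\in O'$, and $x=\Psi_i\circ\Psi_p^{d-1}(x')$. So $x\mapsto x'$ expands the hyperbolic metric of $V$ by a uniform factor. On $O'$ this metric is comparable to $|dz|/|z|$. Hence the lemma holds for paths in $O$.

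\emph{Step 2: paths ending outside $O$.} Let $\Omega=\C\setminus\widehat\K$ and $\Omega'=\Omega\cap(-\Omega)$. The inclusion $\Omega'\subset\Omega$ is strict because of the point $-x_*$. Denote hyperbolic densities by $\varrho$. For $m<n$, the map $g_n$ is a restriction of an iterate of $g_m$. This iterate is a covering over $\Omega\cap\lambda^mV$, and the preimage of that set lies in $\Omega'$. Letting $m\to-\infty$, we get
$$
\varrho_\Omega(g_n(w))\,|g_n'(w)|\ge\varrho_{\Omega'}(w)>\varrho_\Omega(w)\qquad\text{if }g_n(w)\in\Omega.
$$
By scale invariance, $\varrho_{\Omega'}/\varrho_\Omega\ge\Lambda_1>1$ on $\Omega'\setminus O$. Likewise $|z|\varrho_\Omega(z)$ is bounded below on $\Omega$ and bounded above outside $O$. So a path that ends outside $O$, and has $j$ points outside $O$, has expansion at least $c\Lambda_1^j$.

\emph{Step 3.} Cut an arbitrary path at its last point outside $O$. By Steps 1 and 2 its expansion is bounded below, and it is large if many points lie outside $O$. By multiplicativity and Step 1, it is also large if many consecutive points lie in $O$. Every long path has one of these two properties. So for some $k_0$ all paths of $k_0$ steps have expansion at least $2$, and the lemma follows.
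\end{proof}

For functions on $\C^*$ put
$$
L_\gamma u(z)=\sum_{n\in\Z}\ \sum_{g_n(w)=z}\varphi_n(w)\,|g_n'(w)|^{-\gamma}u(w).
$$
This operator commutes with the scaling by $\lambda$. We identify scale invariant functions with functions on the torus $\T=\C^*/\lambda^\Z$, which carries the metric $|dz|/|z|$.

\begin{proposition}\label{prop:spec}
For $\gamma\in\R$ and $\s>0$ there are $Q(\gamma,\s)\in\R$ and a strictly positive $v_{\gamma,\s}\in C^1(\T)$ such that $u_{\gamma,\s}=e^{\s\ell}v_{\gamma,\s}$ satisfies
$$
L_\gamma u_{\gamma,\s}=e^{Q(\gamma,\s)}u_{\gamma,\s}.
$$
Both $Q$ and $v$ extend holomorphically near each real $(\gamma,\s)$. The function $Q$ is convex, and $Q(\gamma,\s)\to\infty$ as $\s\to0$ or $\s\to\infty$. At a minimum of $Q(\gamma,\cdot)$ we have $\partial^2_\s Q>0$ and $\partial_\gamma Q<0$. Finally, $\min_\s Q(\gamma,\s)$ is strictly decreasing in $\gamma$ and has a zero $\gamma_*$.
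\end{proposition}

\begin{proof}
\emph{Step 1: quasi-compactness.} Let $\CM v=e^{-\s\ell}L_\gamma(e^{\s\ell}v)$. The term of index $n$ is the push-forward of a compactly supported $C^1$ function by a local diffeomorphism. It vanishes unless $n\le\ell(z)+2C_0$. Its value and its gradient are $O(e^{(n-\ell(z))\re\s}\|v\|_{C^1})$. So $\CM$ is bounded on $C^1(\T)$ and holomorphic in $(\gamma,\s)$ for $\re\s>0$.

Let the parameters be real, and put $e^Q=\lim_k\|\CM^k1\|_\infty^{1/k}$. By \eqref{eq:full}, $\CM1\ge c\,e^{-C\s}/\s$. So $Q$ is finite and tends to $\infty$ as $\s\to0$. It is convex by H\"older's inequality. Differentiating the sum over paths and using Lemma~\ref{lem:exp}, we get
$$
\|\CM^kv\|_{C^1}\le C\Lambda^{-k}\|\CM^k1\|_\infty\|v\|_{C^1}+C_k\|v\|_\infty.
$$
By Hennion's theorem \cite{He}, the essential spectral radius is at most $e^Q/\Lambda$. The spectral radius is at least $e^Q$. A positive operator whose essential spectral radius is smaller than its spectral radius has the latter as an eigenvalue, with an eigenfunction $v\ge0$ \cite{Nu}.

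\emph{Step 2: simplicity.} We claim that if $v\ge0$ is continuous and not identically zero, then $\CM^kv>0$ everywhere for some $k$. The preimages of $0$ are dense in $J(g)$. So, by (F2), one of them is a point $w\neq0$ with $v(w)>0$. Steps starting in $J(g)$ have non-negative index. None can jump over $0$, since $g_n'\neq0$ on $\supp\varphi_n$. Hence a path of positive weight leads from $w$ to $0$. The ends of the nearby paths fill a neighbourhood of $0$, and so they cover $\T$. This proves the claim.

It follows that the eigenfunction $v$ is strictly positive. Thus its eigenvalue is $e^Q$, and the powers of $e^{-Q}\CM$ are bounded in the supremum norm, which excludes a Jordan block. If $v'$ is another real eigenfunction for $e^Q$, then $v'-v\min(v'/v)$ is non-negative and has a zero, so it vanishes by the claim. Therefore $e^Q$ is a simple isolated eigenvalue. Analytic perturbation theory gives the holomorphic extensions, with the normalization $v_{\gamma,\s}(1)=1$. For nearby real parameters the perturbed eigenfunction is positive, so the perturbed eigenvalue is indeed $e^Q$.

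\emph{Step 3: large $\s$.} Apply Lemma~\ref{lem:skip}(1) to $f=g$ with $n_0=0$, taking $\Delta\subset g^{-1}(U)$. Preimages of $z_0$ accumulate at $\lambda z_0\in J(g)$. So an inverse branch of some $g^m$ maps $\Delta$ compactly into $\lambda\Delta$, and there is $y\in\Delta$ with $g^m(\lambda y)=y$. This piece of orbit stays in $\{\psi=1\}$, and $y$ cannot be jumped over. Hence a path of positive weight, with $k$ steps say, leads from $\lambda y$ to $y$. Going repeatedly around this loop in $\T$ gives $Q(\gamma,\s)\ge(\s-C)/k$.

\emph{Step 4: the derivatives.} Let $\s$ minimize $Q(\gamma,\cdot)$. Write $u=u_{\gamma,\s}$ and consider the Markov operator $\Pi\phi=e^{-Q}L_\gamma(u\phi)/u$. Put $m=\partial_\s\log u=\ell+O(1)$ and $d=\partial^2_\s\log u\in C^1(\T)$. Differentiating the eigenvalue equation twice gives
$$
\Pi m=m,\qquad\Pi(m^2)-(\Pi m)^2=\partial_\s^2Q+d-\Pi d.
$$
The left side of the second identity is a variance. It is positive everywhere, by \eqref{eq:full}. At a minimum of $d$ we have $d\le\Pi d$. Hence $\partial^2_\s Q>0$.

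Adding $(t,t\log(1/|\lambda|))$ to $(\gamma,\s)$ multiplies the contribution of each path to $\CM^k1$ by its expansion raised to the power $-t$. For $t>0$ this lowers $Q$ by at least $t\log\Lambda$. The remaining assertions follow.
\end{proof}

Let $\s_*$ be the minimum point of $Q(\gamma_*,\cdot)$. For $\gamma\ge\gamma_*$ let $\s_-(\gamma)\le\s_+(\gamma)$ be the zeros of $Q(\gamma,\cdot)$. We define
\begin{equation}\label{eq:kappa}
\kappa=\pi\log p\,\sqrt{\frac{\partial_\s^2Q(\gamma_*,\s_*)}{2\,|\partial_\gamma Q(\gamma_*,\s_*)|}},\qquad\theta(\gamma)=\frac{\s_+(\gamma)-\s_-(\gamma)}{\log p}.
\end{equation}
For $\gamma>\gamma_*$ the two zeros are simple, so $\theta$ is analytic there. It is concave because $\{Q\le0\}$ is convex. Being also non-negative and non-constant on a half-line, it is increasing.

Near $(\gamma_*,\s_*)$, the Morse lemma gives $Q=\min Q(\gamma,\cdot)+x^2$, where $(\gamma,x)$ are real analytic coordinates. Solving $Q=0$ for $\gamma>\gamma_*$ yields $\theta(\gamma)\sim\frac{2\pi}\kappa\sqrt{\gamma-\gamma_*}$. For $\gamma=\gamma_*-\eps$, with $\eps>0$ small, $x$ is imaginary, and we obtain a complex root:
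\begin{equation}\label{eq:root}
Q(\gamma,\xi+i\omega)=0,\qquad\xi=\s_*+O(\eps),\qquad\frac{\pi\log p}\omega=\frac\kappa{\sqrt\eps}\,(1+O(\eps)).
\end{equation}
In particular $p^{-\pi/\omega}\asymp e^{-\kappa/\sqrt\eps}$. Since $Q=\partial_\s Q=0$ at $(\gamma_*,\s_*)$, the operator $L_{\gamma_*}$ fixes both
$$
u_*=u_{\gamma_*,\s_*}\qquad\text{and}\qquad\dot u=\partial_\s u_{\gamma_*,\s}|_{\s=\s_*}=(\ell+O(1))\,u_*.
$$

\subsection{Comparing a map with the tower}

\begin{lemma}\label{lem:comp}
Let $f\in\CF$, $\gamma_0\in\R$, $0<3\eta<\s_0$ and $\rho<e^{-3\eta}$. For real $\gamma$ near $\gamma_0$ and complex $\s$ near $\s_0$, the function
$$
\CL_{\gamma,0}u_{\gamma,\s}-e^{Q(\gamma,\s)}u_{\gamma,\s}
$$
and its first two derivatives in $\s$ are uniformly $O(e^{(\s_0-2\eta)\ell})$ on $J^*$.
\end{lemma}

\begin{proof}
The map $g$ has no critical point near $\supp\varphi_0$. So by \eqref{eq:conv} the relevant preimages of a point under $f_n$ and $g_n$ are paired, at distance $O(\zeta\rho^n|\lambda|^n)$, and the derivatives at paired points differ by $O(\zeta\rho^n)$. Since $\varphi_0$ and $v_{\gamma,\s}$ are $C^1$, the terms of index $n\ge n_0$ in $\CL_{\gamma,0}u_{\gamma,\s}$ and $L_\gamma u_{\gamma,\s}$ differ by $O(\zeta\rho^ne^{n\re\s})$. The sum of these differences over $n\le\ell+2C_0$ is $O(\zeta e^{(\re\s-3\eta)\ell})$. The outer step of $f$ and the terms of $L_\gamma$ with $n<n_0$ contribute $O(1)$. Cauchy's estimates within $|\s-\s_0|<\eta$ bound the derivatives.
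\end{proof}

From now on $0<\eta<\log p$ is so small that this lemma applies at each of the finitely many exponents $\s_0$ that we use. We also note that changing $u$ by a bounded amount on a fixed set $\{\ell\le R\}$ changes $\CL_{\gamma,0}u$ by $O(1)$.

\begin{proposition}\label{prop:conv}
For each $\rho<1$ there is $\zeta_0>0$ with the following property. Suppose that $q=1$, that $H$ conjugates $g:U\to V$ to $f$, and that \eqref{eq:close} holds for all $n\ge0$ with $\zeta\le\zeta_0$. Then $\Xi_f(\gamma_*)<\infty$.
\end{proposition}

\begin{proof}
We can take $n_0=0$, and then there are no outer steps. Write $L_{\gamma_*}=L^++L^-$, where $L^-$ collects the negative indices. Let
$$
T=\dot u+Au_*-u_{\gamma_*,\s_*-\eta}.
$$
On $U\setminus\{0\}$ we have $L^-u_*\ge c$, by \eqref{eq:full} for the tower, while $L^-(\dot u-u_{\gamma_*,\s_*-\eta})$ is bounded. Fix $A$ so large that $T\ge0$ and $L^-T\ge0$ on $U\setminus\{0\}$. Since $Q(\gamma_*,\s_*-\eta)>0$,
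$$
L^+T\le L_{\gamma_*}T\le T-c\,e^{(\s_*-\eta)\ell}.
$$
The proof of Lemma~\ref{lem:comp} gives $|\CL_{\gamma_*,0}T-L^+T|\le C\zeta e^{(\s_*-2\eta)\ell}$ on $J^*\subset U$, with $C$ independent of $f$. For small $\zeta$ we get $\CL_{\gamma_*,0}T\le T-c$, and \eqref{eq:super} applies.
\end{proof}

In particular $\Xi_g(\gamma_*)<\infty$. The derivatives in this series are bounded below by Lemma~\ref{lem:skip}(3), so $\gamma_*>0$.

\section{Thermodynamic formalism}\label{sec:thermo}

We show in the Appendix that for $\gamma>0$ and $s\ge0$,
\begin{equation}\label{eq:vp}
s>\CP(\gamma)\ \Longrightarrow\ Z(\gamma,s)<\infty\ \Longrightarrow\ s\ge\CP(\gamma).
\end{equation}
In the estimates for a given $f\in\CF$, constants may depend on $f$, but not on $\gamma$ or $s$.

\subsection{A universal lower bound: Proof of Theorem~\ref{th:rigid}}
Let $\gamma=\gamma_*-\eps$ and let $\xi+i\omega$ be as in \eqref{eq:root}. Put
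$$
E=e^{\xi\ell}v_{\gamma_*,\s_*},\qquad S_A=\omega^{-1}\im\big(e^{-i\omega A}u_{\gamma,\xi+i\omega}\big)\quad(A\ge0).
$$
We have $E\asymp e^{\s_*\ell}$ on $J^*\cap\{\ell\le4/\omega\}$. Moreover, uniformly in $A$,
\begin{equation}\label{eq:S}
\frac{S_A}E=\frac{\sin\omega(\ell-A)}\omega+O(1),\qquad\CL_{\gamma,0}S_A=S_A+O\big((1+A)e^{(\s_*-2\eta)\ell}\big).
\end{equation}
The first estimate holds because $v_{\gamma,\xi+i\omega}=v_{\gamma_*,\s_*}+O(\omega)$. For $A=0$, the second follows from Lemma~\ref{lem:comp}, because $S_0$ is the difference quotient of $u_{\gamma,\s}$ between the roots $\xi\pm i\omega$. For general $A$, use $S_A=\cos(\omega A)S_0-\omega^{-1}\sin(\omega A)\re u_{\gamma,\xi+i\omega}$.

\begin{proposition}\label{prop:lower}
For every $f\in\CF$ and small $\eps>0$, we have $\CP(\gamma_*-\eps)\ge c\,e^{-\kappa/\sqrt\eps}$.
\end{proposition}

\begin{proof}
For $N\le4/\omega$ put
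$$
T=S_A+u_{\gamma,\s_*-\eta}+e^{-\eta N}u_{\gamma,\s_*+\eta}.
$$
On $\{\ell\le N\}$ we have $|T/E-\omega^{-1}\sin\omega(\ell-A)|\le C_1$, with $C_1$ independent of $A$ and $N$. Take $N=A+\pi/\omega+2C_1+C_0$. For fixed $A$ and small $\eps$, the function $T$ is negative where $\ell\le A-2C_1$ and where $N-C_0\le\ell\le N$.

Let $u=\max(T,0)\one_{\ell\le N}$. This function is bounded. It is positive near the level $A+\pi/(2\omega)$, and hence at some point of $J\setminus\K_f$, since $J$ is a continuum and $\K_f$ is a Cantor set.

Consider a point where $u>0$. There $A-2C_1<\ell<N-C_0$. All steps ending there start in $\{\ell\le N\}$, so $\CL_{\gamma,s}u\ge\CL_{\gamma,s}T$. Since $Q(\gamma,\s_*\pm\eta)\ge c$, Lemma~\ref{lem:comp} and \eqref{eq:S} give
$$
\CL_{\gamma,0}T-T\ge e^{\s_*\ell}\big(c\,e^{-\eta\ell}+c\,e^{-\eta(N-\ell)}-C(1+A)e^{-2\eta\ell}\big).
$$
Fix $A$ so large that the first term dominates the third for $\ell>A-2C_1$. On $\{\ell\le N\}$ we have $|T|\le C(1+N-\ell)e^{\s_*\ell}$. Using $1-e^{-s\tau}\le s\tau$, we get
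$$
|\CL_{\gamma,0}T-\CL_{\gamma,s}T|\le Csp^\ell(1+N-\ell)e^{\s_*\ell}.
$$
As $\eta<\log p$, the second term above dominates this for $s=c_1p^{-N}$ with $c_1$ small. Thus $\CL_{\gamma,s}u\ge u$ on $J^*$. By \eqref{eq:poinc} and bounded distortion, $Z(\gamma,s)=\infty$. Hence $\CP(\gamma)\ge s\ge c\,p^{-\pi/\omega}$.
\end{proof}

So $\delta(f)\ge\gamma_*$ for all $f\in\CF$, with equality if $\Xi_f(\gamma_*)<\infty$. Taking $f=g$ gives
$$
\gamma_*=\delta_*.
$$

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
It remains to check the hypothesis of Proposition~\ref{prop:conv}.

(1) Let $H$ be the conjugacy for $F$. After rescaling, $\CR^nF$ is conjugate to $g$ by $H_n$. Since $(H_n)_k=H_{n+k}$, it satisfies \eqref{eq:close} for all indices $k\ge0$, with $\zeta\rho^n$ in place of $\zeta$.

(2) We need a uniform version of (F3). Consider the Banach space of bounded $g$-invariant Beltrami coefficients $\mu$ on $V$ that vanish on $J(g)$, extended by zero to $\C$. For $\|\mu\|<1$ let $H^\mu$ be the solution of the Beltrami equation fixing $0$ and $1$. A conformal conjugacy near the Julia set changes neither $\delta$ nor the convergence of $\Xi$. So we may assume that $f=H^\mu\circ g\circ(H^\mu)^{-1}$, with $\|\mu\|$ small. For $z\in\overline V\cup\{\lambda\}$ put
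$$
D_n(\mu,z)=H^\mu(\lambda^nz)/H^\mu(\lambda^n)-z.
$$
These functions are holomorphic in $\mu$ and vanish at $\mu=0$. They are uniformly bounded for $\|\mu\|\le7/8$, by compactness of normalized quasiconformal maps. For each $\mu$ they tend to zero exponentially, uniformly in $z$, by (F3).

By Baire's theorem, a single exponential bound holds on some ball around a point $\mu_1$ with $\|\mu_1\|<1/4$. For $\|\mu\|\le1/4$, apply the three circles theorem to $t\mapsto D_n(\mu_1+t(\mu-\mu_1),z)$ on $|t|\le5/4$. This gives $|D_n(\mu,z)|\le C\rho^n$ with uniform $C$ and $\rho<1$. The Schwarz lemma improves the bound to $C\|\mu\|\rho^n$. Taking $z=\lambda$ and multiplying over $n$, we find $H^\mu(\lambda^n)=c_\mu\lambda^n(1+O(\|\mu\|\rho^n))$ with $c_\mu\ne0$. Therefore $H^\mu/c_\mu$ satisfies \eqref{eq:close} for all $n\ge0$, with $\zeta=O(\|\mu\|)$.
\end{proof}

\subsection{Green functions and a key proposition}
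Fix $f\in\CF$ and write $\delta=\delta(f)$. Take $n_0$ large and then $\Delta$ small, so that $\psi_{n_0}=0$ on $\Delta$. We consider parameters with $\gamma$ near $\delta$, $0\le s\le1$ and $Z=Z(\gamma,s)<\infty$. Define
$$
G=G_{\gamma,s}=\sum_{k\ge0}\CL_{\gamma,s}^k1,\qquad\nu(u)=\nu_{\gamma,s}(u)=\frac1Z\sum_{k\ge0}\CL^k_{\gamma,s}u(z_0).
$$
Then $G=1+\CL_{\gamma,s}G$ and $G(z_0)=Z$. By \eqref{eq:poinc}, $\nu$ is an atomic probability on the preimages of $z_0$. Let $u,\phi\ge0$ be functions and $C\ge0$ a constant. Telescoping gives
\begin{align}
\nu(\phi)&\le C+u(z_0)/Z&&\text{if }u-\CL_{\gamma,s}u\ge\phi-C,\label{eq:nu1}\\
\nu(u-\CL_{\gamma,s}u)&=u(z_0)/Z&&\text{if }\nu(u)<\infty.\label{eq:nu2}
\end{align}

\begin{lemma}\label{lem:green}
The following hold, with constants independent of $\gamma$ and $s$.
\begin{enumerate}
\item For each $R$, we have $G\le C_RZ$ on $\{\ell\le R\}$.
\item For some $R_0$, we have $G\ge cZ$ on $J\cap\Delta$ and on $\{\ell\ge R_0\}$.
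\item For each non-empty relatively open $Y\subset J$, we have $\nu(Y)\ge c_Y$.
\item If $s>0$, then $\CP(\gamma)<s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call $z\in J^*$ good if $G/Z$ is bounded near $z$, uniformly in the parameters. Points outside $\K_f$ are good, by \eqref{eq:poinc} and bounded distortion. Since $G=1+\CL_{\gamma,s}G$, a point is good if the finitely many steps ending there all start at good points. A bad point would thus give an infinite backward path in $\K_f\setminus\{0\}$, contrary to Lemma~\ref{lem:skip}(2). Now use compactness.

(2) On $J\cap\Delta$, use the equality in \eqref{eq:poinc} and bounded distortion. Every point of $J$ near $0$ is reached from $J\cap\Delta$ by an outer step of weight $1$.

(3) Choose $k$ with $f^k(Y)=J$. Every term $(m,w)$ of $Z$ gives a term $(m+k,w')$ with $w'\in Y$ and $f^k(w')=w$, which is at least $c_Y$ times the original one.

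(4) The partial sums $G_k$ of $G$ are bounded, and $G_k\le1+\CL_{\gamma,s}G_k$. In the last sum, the indices above some $n(s)$ contribute at most $\frac12\sup G_k$. The others contribute a bounded amount, by (1). Hence $G$ is bounded. Since $\sum_n(e^{-s'\tau_n}-e^{-s\tau_n})\to0$ as $s'\uparrow s$, we have $\CL_{\gamma,s'}G\le G-\frac12$ for some $0<s'<s$. Apply \eqref{eq:super} and \eqref{eq:vp}.
\end{proof}

Write $\s_\pm=\s_\pm(\delta)$ and $\theta=\theta(\delta)$.

\begin{proposition}\label{prop:key}
\begin{enumerate}
\item We have $G_{\delta,s}\le CZ(\delta,s)\,e^{\s_-\ell}$.
\item If $\delta=\delta_*$, then $Z(\delta,s)\le C\log(1/s)$ for small $s>0$.
\item If $\delta>\delta_*$, then $\nu_{\gamma,s}(G_{\gamma,s})\le CZ(\gamma,s)$ for $\gamma$ near $\delta$, and for small $s>0$,
$$
\frac1{Z(\delta,s)}\asymp\Phi(s):=\sum_{n\ge0}\min(1,sp^n)\,p^{-\theta n}.
$$
\end{enumerate}
\end{proposition}

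\begin{proof}
Write $\CL_s=\CL_{\delta,s}$, $\CL=\CL_0$ and $u_\s=u_{\delta,\s}$. If $\delta>\delta_*$, take $\eta<\s_+-\s_-$.

\emph{Step 1: barriers.} Put $\alpha(\ell)=e^{\s_-\ell}$ and $a^\pm=u_{\s_-}\mp u_{\s_--\eta}$. Put also
\begin{align*}
\beta(\ell)&=e^{\s_+\ell},&b^\pm&=u_{\s_+}\pm u_{\s_+-\eta}&&\text{if }\delta>\delta_*,\\
\beta(\ell)&=(1+|\ell|)e^{\s_*\ell},&b^\pm&=\dot u\mp u_{\s_*-\eta}&&\text{if }\delta=\delta_*.
\end{align*}
Choose $R_1>\max(R_0,\ell(z_0))$ such that $a^\pm\asymp\alpha$ and $b^\pm\asymp\beta$ on $\{\ell>R_1\}$. Redefine the four functions to be zero on $\{\ell\le R_1\}$. We have $Q(\delta,\s_--\eta)>0$, and $Q(\delta,\s_+-\eta)<0$ if $\delta>\delta_*$. So at deep levels the second summands dominate the errors of Lemma~\ref{lem:comp}. Hence, for some $R>R_1$,
\begin{equation}\label{eq:barrier}
\pm(a^\pm-\CL a^\pm)\ge1\quad\text{and}\quad\pm(b^\pm-\CL b^\pm)\ge1\qquad\text{on }\{\ell>R\}.
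\end{equation}

\emph{Step 2: upper bounds for $G$.} Let $Y=Z\,(C_R\one_{\ell\le R}+Aa^+)$. If $A$ is large, then $1+\CL Y\le Y$ on $\{\ell>R\}$. Elsewhere $G\le Y$, by Lemma~\ref{lem:green}(1). By induction, all partial sums of $G_{\delta,s}$ are at most $Y$. This proves (1).

Suppose $\delta>\delta_*$, and put $\widetilde u=u_{\gamma,\s_+-\eta}$ for $\gamma$ near $\delta$. After increasing $R$, Lemma~\ref{lem:comp} gives
\begin{equation}\label{eq:lyap}
\CL_{\gamma,s}\widetilde u\le(1-c)\widetilde u+C\one_{\ell\le R}.
\end{equation}
The same induction, with $\widetilde u$ in place of $a^+$, yields $G_{\gamma,s}\le CZ\widetilde u$. By \eqref{eq:nu1}, $\nu(\widetilde u)\le C$. This proves the first claim of (3).

We also get $Z(\delta,0)=\infty$ when $\delta>\delta_*$. Otherwise $Y=\widetilde u+AG_{\delta,0}$ would satisfy $\CL Y\le(1-c)Y$ for large $A$. By \eqref{eq:step}, $\CL_{\gamma,0}\le e^{C|\gamma-\delta|}\CL$ on non-negative functions. So \eqref{eq:super} would give $\CP(\gamma)=0$ for some $\gamma<\delta$, which is impossible.

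Claim (2) is trivial if $Z(\delta,0)<\infty$. From now on we may therefore assume that $Z(\delta,0)=\infty$. We take $\gamma=\delta$ and $s>0$, so $Z<\infty$ by \eqref{eq:vp}.

\emph{Step 3: an invariant function.} By (1) and Tychonoff's theorem, $G_{\delta,s}/Z(\delta,s)$ has a cluster point $\phi$ as $s\to0$, for the topology of pointwise convergence. Since $\CL$ is a finite sum at each point, $\CL\phi=\phi$. Also $\phi(z_0)=1$, $0\le\phi\le C\alpha$, and $\phi\ge c$ on $\{\ell\ge R_0\}$.

We claim that $\phi\asymp\alpha$ on $\{\ell>R_1\}$. Choose $c_0>0$ with $c_0a^-\le\phi$ on $\{\ell\le R\}$. Let $t\ge0$ be minimal such that $c_0a^-\le\phi+tb^+$ everywhere. Applying $\CL$ and \eqref{eq:barrier} gives
$$
c_0a^-+c_0\le\phi+tb^+\qquad\text{on }\{\ell>R\}.
$$
Now $a^-/b^+\to0$ as $\ell\to\infty$, and $b^+$ is bounded on bounded ranges of levels. So a positive $t$ could be decreased. Thus $t=0$, which proves the claim.

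Put $k_s=\min(1,sp^\ell)\,\alpha(\ell)$. The function $\phi-\CL_s\phi=(\CL-\CL_s)\phi$ is non-negative and at most $Ck_s$, by \eqref{eq:step}. By \eqref{eq:full} and the claim, it is at least $ck_s$ beyond some level $R_2$. So \eqref{eq:nu1} and \eqref{eq:nu2} give
\begin{equation}\label{eq:Z}
1/Z\ge c\,\nu(k_s\one_{\ell\ge R_2}),\qquad\text{and}\qquad1/Z\le C\nu(k_s)\ \text{ if }\delta>\delta_*.
\end{equation}
For the second inequality we used $\nu(\phi)\le C\nu(\widetilde u)<\infty$.

\emph{Step 4: the mass of deep levels.} Let $b=\max(b^--Aa^+,0)$, with $A$ so large that $b=0$ on $\{\ell\le R\}$. By \eqref{eq:barrier}, $\CL b\ge b+\one_{b>0}$ everywhere. The bounded function $u=b\one_{\ell\le n}$ vanishes at $z_0$, and
$$
u-\CL_su\le\begin{cases}-\one_{b>0}+Csp^\ell\beta(\ell)&\text{if }\ell\le n-C_0,\\C\beta(n)&\text{if }n-C_0<\ell\le n,\\0&\text{if }\ell>n.\end{cases}
$$
The set $\{b>0\}$ contains all sufficiently deep levels. By \eqref{eq:nu2} and Lemma~\ref{lem:green}(3), for all real $n$ larger than a constant,
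\begin{equation}\label{eq:mass}
c\le\nu\big(sp^\ell\beta(\ell)\one_{\ell\le n}\big)+\beta(n)\,\nu(n-C_0<\ell\le n).
\end{equation}

Let $N=\log_p(1/s)$. If $\delta=\delta_*$, take $n=N$. The right side of \eqref{eq:mass} is then at most $CN\nu(k_s)$, which is at most $CN(1/Z+s)$ by \eqref{eq:Z}. This proves (2).

Let $\delta>\delta_*$, and put $u=\min(b^+,e^{\eta n}\widetilde u)$ for $n\ge0$. By \eqref{eq:barrier} and \eqref{eq:lyap}, $u-\CL_su$ is non-negative on $\{\ell>R\}$, and it is at least $-\CL b^+\ge-C$ elsewhere. On $\{\ell\ge n+C\}$ the minimum is $e^{\eta n}\widetilde u$, so there $u-\CL_su\ge c\,e^{\s_+n}$. By \eqref{eq:nu1},
$$
\nu(\ell\ge n)\le Ce^{-\s_+n}.
$$
Thus the first term on the right of \eqref{eq:mass} is at most $Csp^n$. It follows that
$$
\nu(n-C_0<\ell\le n)\ge c\,e^{-\s_+n}\qquad\text{for }C\le n\le N-C.
$$
Insert these two bounds in \eqref{eq:Z}, and recall that $e^{\s_--\s_+}=p^{-\theta}$. The terms with $C\le n\le N-C$ make up a definite fraction of $\Phi(s)$. This completes the proof of (3).
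\end{proof}

\subsection{The essential singularity: Proof of Theorem~\ref{th:flat}}
The lower bound is Proposition~\ref{prop:lower}. For the upper bound let $\delta(f)=\delta_*$ and $\gamma=\delta_*-\eps$. We construct a supersolution for $\CL_{\gamma,s}$, where $s=p^{D-N}$ and
$$
N=\pi/\omega-C_2\ \text{ if }\Xi_f(\delta_*)<\infty,\qquad N=c_2/\omega\ \text{ otherwise}.
$$
The constants will be chosen in the order $A$, $B$, then $C_2$ or $c_2$, then $D$. Finally $\eps$ is taken small.

Write $Z=Z(\delta_*,s)$ and $G=G_{\delta_*,s}$. We have $Z\le C$ in the first case, and $Z\le CN$ in the second, by Proposition~\ref{prop:key}(2). In both cases $\eps Z\to0$. By Proposition~\ref{prop:key}(1),
\begin{equation}\label{eq:G}
\CL_{\gamma,s}G\le(1+C\eps)(G-1)\le G-1+C\eps Ze^{\s_*\ell}.
\end{equation}
To absorb the last term we use the second difference $W=u_{\gamma,\xi}-\re u_{\gamma,\xi+i\omega}$. We have $Q(\gamma,\xi)\ge c\eps$ and $\omega^2\asymp\eps$. So Taylor's formula and Lemma~\ref{lem:comp} give, on $\{\ell\le4/\omega\}$,
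$$
|W|\le C\omega^2(1+\ell^2)e^{\s_*\ell},\qquad\CL_{\gamma,0}W\ge W+c\,\eps e^{\s_*\ell}-C\eps e^{(\s_*-2\eta)\ell}.
$$
Put $T=S_0-u_{\gamma,\s_*-\eta}-BZW$, and let $\eps$ be so small that $B\eps Z\le1$. The function $Ce^{(\s_*-2\eta)\ell}-c\,e^{(\s_*-\eta)\ell}$ is bounded above. Therefore, on $\{\ell\le4/\omega\}$ and with constants independent of $B$,
\begin{align}
\CL_{\gamma,0}T&\le T-cB\eps Ze^{\s_*\ell}+C,\label{eq:T1}\\
T/E&=\omega^{-1}\sin\omega\ell+O(1)+O(BZ\omega^2\ell^2).\label{eq:T2}
\end{align}

In the first case, the last term of \eqref{eq:T2} is $O(B\omega|\ell|)$. This is small compared with $|\ell|$ for $\ell\le\pi/(2\omega)$, and it is $O(B)$ beyond. We take $C_2$ large in terms of $B$. In the second case, that term is $O(Bc_2^2|\ell|)$ for $\ell\le N+C_0$, and we take $c_2$ small in terms of $B$. In both cases there is $R$, independent of $B$, such that
$$
T\ge0\ \text{ on }\{R\le\ell\le N+C_0\},\qquad|T|\le C\ \text{ on }\{\ell\le R\},
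$$
with $C$ also independent of $B$. Moreover, there is $m\ge c$ such that
$$
T\ge m\,e^{\s_*\ell}\ \text{ on }\{N<\ell\le N+C_0\},\qquad T\le C'm(1+|N-\ell|)e^{\s_*\ell}\ \text{ on }\{\ell\le N+C_0\}.
$$
Here $m\asymp1$ in the first case and $m\asymp N$ in the second, and $C'$ is independent of $D$ and $\eps$.

Let $Y=\max(T,0)$ on $\{\ell\le N+C_0\}$ and $Y=me^{\s_*\ell}$ elsewhere. We claim that $u=Y+AG$ satisfies $\CL_{\gamma,s}u\le u-1$.

Steps ending in $\{\ell\le N\}$ start where $Y=T+O(\one_{\ell\le R})$. So on $\{\ell\le N\}$, \eqref{eq:T1} gives
$$
\CL_{\gamma,s}Y\le\CL_{\gamma,0}Y\le Y-cB\eps Ze^{\s_*\ell}+C_3,
$$
with $C_3$ independent of $B$. Take $A=C_3+1$, and then $B$ large compared with $A$. Adding $A$ times \eqref{eq:G} proves the claim on $\{\ell\le N\}$.

On $\{\ell>N\}$ we have $Y\ge me^{\s_*\ell}$. For large $D$,
$$
\CL_{\gamma,s}Y\le Cm\sum_{n\in\Z}e^{-p^{\,n+D-N}}(1+|N-n|)e^{\s_*n}\le Cm(1+D)e^{\s_*(N-D)}\le Y/2.
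$$
For small $\eps$, the error $CA\eps Ze^{\s_*\ell}$ from \eqref{eq:G} is also at most $Y/2$. This proves the claim.

By \eqref{eq:super} and \eqref{eq:vp}, $\CP(\gamma)\le p^{D-N}$. In view of \eqref{eq:root}, this is the required bound in both cases. \qed

\subsection{The power laws: Proof of Theorem~\ref{th:power}}
The properties of $\theta$ were established after \eqref{eq:kappa}. Let $\delta=\delta(f)>\delta_*$. For small $s>0$ let $\gamma_s<\delta$ be the solution of $\CP(\gamma_s)=s$. By \eqref{eq:vp}, the function $y(\gamma)=1/Z(\gamma,s)$ is positive and smooth for $\gamma>\gamma_s$. By Lemma~\ref{lem:green}(4), $Z(\gamma_s,s)=\infty$. So Fatou's lemma gives $y(\gamma)\to0$ as $\gamma\downarrow\gamma_s$. For $\gamma_s<\gamma\le\delta$,
$$
y'(\gamma)=\frac1{Z^2}\sum_{m\ge0}\ \sum_{f^m(w)=z_0}e^{-sm}|(f^m)'(w)|^{-\gamma}\log|(f^m)'(w)|.
$$

Along a path of $k$ steps the logarithm is at most $Ck$. By Proposition~\ref{prop:key}(3),
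$$
y'\le\frac C{Z^2}\sum_{k\ge0}(k+1)\CL_{\gamma,s}^k1(z_0)=\frac{C\,\nu(G)}Z\le C.
$$
For a lower bound, apply Lemma~\ref{lem:skip}(3) with $Y=J\cap\overline\Delta$, and cut each orbit at each of its visits to $\Delta$. By the equality in \eqref{eq:poinc} and Lemma~\ref{lem:green}(2),(3),
$$
y'\ge\frac{c\,\nu(G\one_\Delta)-C}Z\ge c-Cy.
$$
The upper bound shows that $y$ is uniformly small on $(\gamma_s,\delta]$ when $s$ is small. Hence $y'\asymp1$ on this interval, and
$$
\delta-\gamma_s\asymp y(\delta)\asymp\Phi(s).
$$
The sum $\Phi(s)$ is comparable to $s^\theta$, $s\log(1/s)$ or $s$, according as $\theta<1$, $\theta=1$ or $\theta>1$. Inverting these relations proves the theorem. \qed

\subsection{Equilibrium states: Proof of Theorem~\ref{th:eq}}
By Lemma~\ref{lem:meas} below, $\mu_\K$ is the only invariant probability with $\chi=0$. It is an equilibrium state for every $\gamma\ge\delta=\delta(f)$. If $\mu$ is an equilibrium state at such a $\gamma$, then
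$$
\CP(\gamma-\eps)\ge\eps\,\chi(\mu).
$$
The left side is $o(\eps)$ if $\gamma>\delta$. By Theorems~\ref{th:flat} and \ref{th:power}, it is also $o(\eps)$ if $\gamma=\delta$ and $\theta(\delta)\le1$. In these cases $\mu=\mu_\K$.

If $\theta(\delta)>1$, choose invariant probabilities $\mu_\eps$ with $h_{\mu_\eps}-(\delta-\eps)\chi(\mu_\eps)\ge c\eps$. Since $\CP(\delta)=0$, we have $\chi(\mu_\eps)\ge c$. Entropy is upper semicontinuous for polynomials \cite{Ly}, and hence for $f$ by straightening. The exponent is continuous by Lemma~\ref{lem:meas}. So any accumulation point of $\mu_\eps$ is an equilibrium state at $\delta$ with positive exponent. \qed

\section*{Appendix: Invariant measures and the Poincar\'e series}

For rational maps, the variational pressure can be computed from preimages \cite{PRS}. We include the standard argument for the quadratic-like maps considered here.

\begin{lemma}\label{lem:meas}
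For $f\in\CF$, the exponent $\chi$ is finite and continuous on the invariant probabilities. It vanishes at $\mu_\K$ and is positive elsewhere.
\end{lemma}

\begin{proof}
For $i<p$ the compact set $\Psi_i(\overline U)$ omits $0$, since $g^{p-i}\circ\Psi_i$ has no critical point. So it misses $\lambda^{k_0}U$ for some $k_0\ge1$. If $0<j<p^{n-k_0}$, then one of the first $n-k_0$ indices in \eqref{eq:ifs} is less than $p$, and hence $g^j(\lambda^nU)$ misses $\lambda^nU$. If $0<j<\tau_n$ is not a multiple of $q$, then $f^j(H(\lambda^nU))$ stays away from $0$ for large $n$. So return times to $H(\lambda^nU)$ are at least $cp^n$, and every invariant probability satisfies $\mu(\ell\ge n)\le Cp^{-n}$. Thus $\log|f'|$ is uniformly integrable, and $\chi$ is finite and continuous.

We have $\chi(\mu_\K)=\int_{H(\lambda^n\K)}\log|f_n'|\,d\mu_\K$. By \eqref{eq:conv} the integrand is $O(1+|\ell-n|)$. So the integral is $O(p^{-n})$ for every large $n$, and it vanishes. Any other ergodic probability charges a compact subset of $J\setminus\K_f$. Its exponent is positive by Lemma~\ref{lem:skip}(3) and Birkhoff's theorem.
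\end{proof}

We use Katok's theorem in the form of \cite[Theorem 11.6.1]{PU}: an ergodic measure of positive exponent can be approximated, in entropy and in exponent, by ergodic measures on conformal expanding repellers. Together with Lemma~\ref{lem:meas} and Bowen's formula, it identifies the first zero of $\CP$ with the hyperbolic dimension. The next lemma implies \eqref{eq:vp}.

\begin{lemma}
Let $\gamma>0$, let $Z_m=\sum_{f^m(w)=z_0}|(f^m)'(w)|^{-\gamma}$, and let $P_0=\limsup_m\frac1m\log Z_m$. Then $\CP(\gamma)=\max(P_0,0)$.
\end{lemma}

\begin{proof}
By bounded distortion, $z_0$ can be replaced in $P_0$ by any point of $J\setminus\K_f$, such as a periodic point. The pressure of a transitive expanding repeller is computed from the preimages, within it, of one of its periodic points. So that pressure is at most $P_0$. Katok's theorem and Lemma~\ref{lem:meas} now give $0\le\CP(\gamma)\le\max(P_0,0)$.

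Conversely, let $\Delta'$ be the disc concentric with $\Delta$ of half the radius, and choose $k$ with $f^k(J\cap\Delta')=J$. For each $w\in f^{-m}(z_0)$ choose $w'\in\Delta'$ with $f^k(w')=w$. For large $m$, the inverse branches of $f^{m+k}$ that send $z_0$ to these points $w'$ map $\overline\Delta$ onto disjoint subsets of $\Delta$. They define an expanding repeller for $f^{m+k}$. By bounded distortion, and since $|(f^k)'|$ is bounded on $J$, its pressure is at least $\log Z_m-C$. Hence $(m+k)\CP(\gamma)\ge\log Z_m-C$, and $\CP(\gamma)\ge P_0$.
\end{proof}

\end{document}
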